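\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\subseteq}
\newcommand{\Gh}{\widehat G}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}

\title{An algebraic inverse theorem for polynomials of arbitrary independent real random variables, and a uniform version of Birch's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
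\noindent Let $f$ be a polynomial of degree $d$, evaluated at independent real random variables whose point probabilities are at most $p$. How likely can $f$ be to take a particular value? The Schwartz--Zippel lemma gives the bound $O(p)$, while integer examples of every rank have point probabilities of order at least $p^d$. We prove the bound $O(p^{d-\eps})$ unless the squarefree degree-$d$ terms of $f$ agree with those of a form of bounded Schmidt rank. More generally, for every $k$ we prove a theorem of Elekes--R\'onyai type with the essentially optimal exponent $k-\eps$.

We also give an application to Diophantine equations. For every $k$, a nonsingular form of any degree $d$ in $n\ge n_0(k)$ variables has $O_{n,d}(N^{n-\min(d,k)})$ integer zeros of height at most $N$. In particular, in sufficiently many variables the upper bound in Birch's theorem holds with a constant independent of the coefficients.
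\end{abstract}

\section{Introduction}

Consider a polynomial $f\in\CC[x_1,\dots,x_n]$ of degree $d$ and a vector $X=(X_1,\dots,X_n)$ of independent real random variables. The \emph{anti-concentration} problem asks for upper bounds on the point probabilities $\Pr(f(X)=z)$. The \emph{inverse} problem asks what $f$ must look like when one of these probabilities is large.

Jin, Kwan, Sauermann and Wang~\cite{JKSW} point out that three well-studied subjects are instances of this problem. The first is the polynomial Littlewood--Offord problem, in which the $X_i$ are uniformly random signs and $n$ is large. Here the optimal general bound is now known (see \cite{MNV16,Gre26}). Costello~\cite{Cos13} proposed that much stronger bounds should hold in the absence of algebraic structure, and Kwan and Sauermann~\cite{KS20} proved an inverse theorem of this kind. They showed that a quadratic polynomial with bounded coefficients, whose point probabilities are much larger than the ``generic'' value $1/n$, is close to a form of low rank. The assumption on the coefficients was removed in \cite{JKSW}.

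The other two subjects concern a fixed number of variables, each taking many values. In the Elekes--R\'onyai--Szab\'o problem, each $X_i$ is uniform on an arbitrary set $A_i$ of size $N$. In Diophantine geometry, each $X_i$ is uniform on $\{1,\dots,N\}$. In both cases the Schwartz--Zippel lemma bounds the point probabilities by $d/N$. The generic value is $N^{-d}$, because an integer polynomial takes only $O_f(N^d)$ values on $\{1,\dots,N\}^n$.

For arbitrary sets, the known bounds are far from $N^{-d}$. Elekes and R\'onyai~\cite{ER00} and Elekes and Szab\'o~\cite{ES12} showed that the trivial bounds can be improved unless $f$ is related to a group law, and Bays and Breuillard~\cite{BB21} extended this to varieties of every dimension. Raz and Shem-Tov~\cite{RS20} proved that $|f(A_1\times\dots\times A_n)|=\Omega(N^{3/2})$ for real polynomials depending on $n\ge3$ variables, apart from those of a special additive or multiplicative form. Jahn and Raz~\cite{JR25} obtained exponents approaching $5/2$ under a rank hypothesis different from ours. Larger exponents are known for particular polynomials, such as long sums of products (see for example Balog and Roche-Newton~\cite{BR15}). As far as we know, no general algebraic condition has been shown to give the exponent $d-\eps$.

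In this paper we show that high rank is such a condition, whatever the coefficients and the distributions may be. The \emph{Schmidt rank} of a form $h$ of degree $d\ge2$ is the least $K$ such that $h=g_1g_1'+\dots+g_Kg_K'$ for complex forms $g_i,g_i'$ of positive degree. For $0<p\le1$, we say that $X$ is \emph{$p$-spread} if its entries are independent real random variables with $\Pr(X_i=a)\le p$ for all $i$ and $a$.

\begin{thm}\label{thm:inverse}
For any integer $d\ge2$ and any $0<\eps\le1$, there are constants $K=K(d,\eps)$ and $C=C(d,\eps)$ with the following property. Let $f\in\CC[x_1,\dots,x_n]$ have degree at most $d$, let $X$ be $p$-spread, and suppose that
\[\sup_{z\in\CC}\Pr(f(X)=z)\ge Cp^{d-\eps}.\]
Then there is a degree-$d$ form $h$ of Schmidt rank at most $K$ such that every squarefree monomial of degree $d$ has the same coefficient in $f$ and in $h$.
\end{thm}

The integer examples above show that the exponent $d$ cannot be increased. It is also necessary to ignore the monomials that are not squarefree. Indeed, $x_1^d+\dots+x_n^d$ has Schmidt rank at least $n/2$, but it takes at most $nN$ values when every $A_i$ equals $\{1^{1/d},2^{1/d},\dots,N^{1/d}\}$.

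Our method applies to Taylor coefficients of any order. For $k\ge2$ and $x\in\CC^n$, let $\rank_k(f,x)$ be the least Schmidt rank of a degree-$k$ form that has the same squarefree degree-$k$ coefficients as the polynomial $y\mapsto f(x+y)$. In the next two theorems, the rank requirement does not depend on the degree of $f$.

\begin{thm}\label{thm:local}
For any integer $k\ge2$ and any $0<\eps\le1$, there is $K=K(k,\eps)$ with the following property. If $f\in\CC[x_1,\dots,x_n]$ has degree at most $d$ and $X$ is $p$-spread, then
\[\sup_{z\in\CC}\Pr\big(f(X)=z\text{ and }\rank_k(f,X)>K\big)=O_{k,\eps,d,n}(p^{k-\eps}).\]
\end{thm}

\begin{thm}\label{thm:expand}
For any integer $k\ge2$ and any $0<\eps\le1$, there is $K=K(k,\eps)$ with the following property. Let $f\in\CC[x_1,\dots,x_n]$ have degree at most $d$, and suppose that $\rank_k(f,x)>K$ for at least one $x\in\CC^n$. Then all sets $A_1,\dots,A_n\su\RR$ of size $N$ satisfy
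\[|f(A_1\times\dots\times A_n)|=\Omega_{k,\eps,d}(N^{k-\eps}).\]
\end{thm}

Integer polynomials of degree $k$ show that in both theorems the exponent $k$ is best possible.

\subsection{Integer points on hypersurfaces}

Let $F$ be a nonsingular integer form of degree $d$ in $n$ variables, and let $Z(F,N)$ be its number of integer zeros in $[-N,N]^n$. Birch~\cite{Bir62} proved an asymptotic formula for $Z(F,N)$ when $n>(d-1)2^d$, which in particular gives $Z(F,N)=O_F(N^{n-d})$. Schmidt~\cite{Sch85} proved a similar theorem for forms of high rank. These results leave two gaps.

The first is that the constants depend on $F$. The dependence can be made polynomial in the coefficients (see van Ittersum~\cite{vI}), but this gives nothing when the coefficients are large compared with $N$. Many applications need bounds that are uniform in the coefficients. One example is the work of Grebennikov and Kwan~\cite{GK25}, which reduces geometric Littlewood--Offord problems to counting lattice points. For $d\ge4$, the dimension growth theorem of Salberger~\cite{Sal23} gives the uniform exponent $n-2+\eps$. The uniform exponent $n-3+\eps$ was obtained by Marmon~\cite{Mar10} for $d\ge4$ and $n\ge29$, and by Verzobio~\cite{Ver25} for $d\ge50$ and $n\ge5$.

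The second gap is that Birch's theorem needs $d=O(\log n)$. For unrestricted degrees, Heath-Brown~\cite{HB94} obtained the exponent $n-3+O(1/n)$ when $d\ge3$, and Marmon~\cite{Mar10} obtained $n-4+O(1/n)$ when $d\ge4$. Better bounds are available when $d$ is roughly $n^n$ or larger~\cite{SW10}. Between these two ranges we know of no general bound with exponent below $n-4$, even with a constant depending on $F$.

The following theorem addresses both gaps. The \emph{singular locus} of a form is the set of points of $\CC^n$ at which its gradient vanishes.

\begin{thm}\label{thm:birch}
For any integers $k,r\ge1$ there is $K=K(k,r)$ with the following property. Let $d\ge2$, let $f_1,\dots,f_r\in\CC[x_1,\dots,x_n]$ have degree $d$, and let $F_1,\dots,F_r$ be their degree-$d$ parts. Suppose that the singular locus of every nontrivial linear combination of $F_1,\dots,F_r$ has codimension at least $K$. Then for every integer $N\ge1$,
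\[\big|\{x\in\ZZ^n\cap[-N,N]^n: f_1(x)=\dots=f_r(x)=0\}\big|=O_{n,d,k,r}\big(N^{n-r\min(d,k)}\big).\]
\end{thm}

Taking $k=d$, we obtain Birch's exponent $n-rd$, with no $\eps$, no logarithmic factor and no dependence on the coefficients. This exponent is best possible. Taking $k=3$, we confirm a conjecture of Verzobio~\cite{Ver25} (the uniform exponent $n-3+\eps$ for all $d\ge3$) for all sufficiently large $n$. For large degrees, our proof also gives
\[Z(F,N)=O_{n,d}\big(N^{n-c\min(d,\log n)}\big)\]
for every nonsingular form, where $c>0$ is an absolute constant (see Lemma~\ref{lem:large-degree}).

\subsection{Outline of the paper and the proofs}

In Section~\ref{sec:key} we prove an anti-concentration inequality for systems of polynomials whose variables are divided into $k$ blocks (Lemma~\ref{lem:key}). We cut the range of one block into small cells. The zero set meets few cells, so it is much denser in the cells that it does meet. Sampling several zeros from one cell then produces a larger system in the other $k-1$ blocks. Each such step gains nearly a factor of $N$ per equation, and a tangent space calculation shows that the new system again has high rank.

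In Section~\ref{sec:deduce} we deduce Theorems~\ref{thm:inverse}--\ref{thm:expand}, by finding suitable disjoint blocks of variables.

In Section~\ref{sec:integer} we prove Theorem~\ref{thm:birch}. The case $d>k$ follows from Lemma~\ref{lem:key}. When $d\le k$ we cannot afford any loss in the exponent, so we give a separate Fourier-analytic argument. Without control of the coefficients, one cannot say \emph{where} the large values of a Weyl sum occur. Instead, we bound the measure of the set on which they occur (Lemma~\ref{lem:measure}). This bound is proved in Section~\ref{sec:measure}, again by an induction that trades degree for a larger number of equations. Section~\ref{sec:concluding} contains some concluding remarks.

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$ and $e(u)=e^{2\pi iu}$. For a vector $u$, we write $|u|$ for the largest absolute value of an entry, and $\Vert u\Vert$ for the largest distance from an entry to the nearest integer. Implicit constants may depend on the number of variables, the degrees and other fixed integer parameters. They never depend on the coefficients of a polynomial or on the sets from which its variables are drawn.

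A subset of $\CC^m$ is \emph{constructible} if it is defined by a Boolean combination of polynomial equations. It has \emph{bounded complexity} if the number and the degrees of these equations are $O(1)$. The empty set has infinite codimension. We use two standard facts (see \cite{BPR06}): the class of constructible sets of bounded complexity is closed under projections, and the real points of such a set form $O(1)$ connected components. By the first fact, all the constructible sets below have bounded complexity.

\section{A technical anti-concentration inequality for systems}\label{sec:key}

To state our inequality, we need Naslund's partition rank~\cite{Nas20}.

\begin{defn}
An \emph{$\ell$-tensor} is a multilinear form $T\colon(\CC^m)^\ell\to\CC$. For $\ell\ge2$, its \emph{rank} is the least $K$ such that $T=U_1V_1+\dots+U_KV_K$, where for each $i$ the factors $U_i$ and $V_i$ are multilinear forms in complementary nonempty sets of the $\ell$ arguments. A $1$-tensor has rank $0$ if it is zero, and rank $\infty$ otherwise. The rank of a tuple $T=(T_1,\dots,T_r)$ of $\ell$-tensors is the least rank of $c\cdot T=c_1T_1+\dots+c_rT_r$ over all nonzero $c\in\CC^r$.
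\end{defn}

Let $f=(f_1,\dots,f_r)$ be a tuple of polynomials on $(\CC^m)^k$, so that the variables form $k$ blocks of size $m$. We write $D_i$ for the derivative with respect to the $i$-th block. At each point, $D_1\cdots D_\ell f$ is an $r$-tuple of $\ell$-tensors.

\begin{lem}\label{lem:key}
Fix integers $k,r,m,d\ge1$ and $j\ge2$, and let
\[\alpha_k=1+(k-1)(1-1/j)^2.\]
Let $f=(f_1,\dots,f_r)$ be polynomials of degree at most $d$ on $(\CC^m)^k$, and let $Z$ be the set of points at which $f=0$ and $D_1\cdots D_kf$ has rank at least $r(4j)^k$. If $X$ is uniform on a product of $km$ subsets of $\RR$, each of size $N$, then
\[\Pr(X\in Z)=O(N^{-r\alpha_k}).\]
\end{lem}

Before the proof, we discuss its ingredients. Cutting a Cartesian product into cells and counting tuples within each cell is a known way to prove incidence bounds for curves; see Solymosi and de Zeeuw~\cite{SZ18}. Replacing one block of variables by several copies is a form of decoupling, as in \cite{CTV06,JKSW}. Our contribution is to iterate these steps through systems of growing size. The iteration is loosely analogous to the repeated van der Corput differencing in \cite{HB94,Mar10}.

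The first ingredient is the following standard fact.

\begin{lem}\label{lem:grid}
Let $Y\su\CC^m$ be a constructible set of bounded complexity and of dimension at most $w$. Suppose that each of the finite sets $A_1,\dots,A_m\su\RR$ is divided into at most $R$ groups of consecutive elements, so that $A_1\times\dots\times A_m$ is divided into cells. Then $Y$ meets $O(R^w)$ cells. In particular,
\[|Y\cap(A_1\times\dots\times A_m)|=O(\max_i|A_i|^w).\]
\end{lem}

\begin{proof}
Separate neighbouring groups by walls of the form $\{x_i=a\}$. Choose the numbers $a$ to be algebraically independent over a countable field over which $Y$ is defined. Then no point of $Y$ lies on more than $w$ walls.

The walls divide $\RR^m$ into closed boxes. Given a box that meets $Y$, take a face of least dimension that meets $Y$ (possibly the box itself). This face spans a real flat $\Lambda$, which is an intersection of at most $w$ walls. Since $Y$ avoids the relative boundary of the face, the face contains a whole connected component of $Y\cap\Lambda$. There are $O(R^w)$ possible flats, each gives $O(1)$ components, and each component lies in at most $2^m$ boxes. For the last assertion, take the groups to be singletons.
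\end{proof}

The second ingredient says that a family of tensors whose derivative has high rank can only rarely have low rank. Tangent space arguments of this type are familiar in the study of tensor ranks (see for example \cite{CM22}). If $\Phi$ is a polynomial map from $\CC^m$ to the space of $\ell$-tensors, we view its derivative $D\Phi(y)$ as an $(\ell+1)$-tensor.

\begin{lem}\label{lem:tangent}
Let $\ell,r,K,K'\ge1$. Let $\Phi=(\Phi_1,\dots,\Phi_r)$ be polynomial maps from $\CC^m$ to the space of $\ell$-tensors, and let $E$ be a linear space of $\ell$-tensors. Let $Y$ be the set of $y\in\CC^m$ such that $D\Phi(y)$ has rank at least $K$, but some nontrivial combination $c\cdot\Phi(y)$ differs from an element of $E$ by a tensor of rank less than $K'$. Then
\[\codim Y\ge K-2K'-r-\dim E.\]
\end{lem}

\begin{proof}
Suppose that $Y$ is nonempty and has codimension $\gamma$, and let $(E_a)_a$ be a basis of $E$. For each $y\in Y$ there is an identity
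\begin{equation}\label{eq:decomp}
c\cdot\Phi(y)=\sum_ab_aE_a+\sum_iU_iV_i,
\end{equation}
where $c\ne0$ and the last sum has fewer than $K'$ terms (it is empty if $\ell=1$). There are finitely many ways to distribute the arguments among the $U_i$ and $V_i$. For one of these ways, the constructible set of all solutions $(y,c,b,U,V)$ with $y\in Y$ has a projection to $\CC^m$ of codimension $\gamma$. By generic smoothness, this projection has a local holomorphic section. That is, there is a complex manifold $M\su Y$ of codimension $\gamma$ on which \eqref{eq:decomp} holds with $c,b_a,U_i,V_i$ holomorphic in $y$.

Fix $y\in M$. Differentiating \eqref{eq:decomp} in a direction $v$ tangent to $M$ gives
\[c\cdot D\Phi(y)[v]=-\sum_{a=1}^rDc_a[v]\,\Phi_a(y)+\sum_aDb_a[v]\,E_a+\sum_i\big(DU_i[v]\,V_i+U_i\,DV_i[v]\big).\]
Extend each linear function of $v$ on the right-hand side to all of $\CC^m$. The right-hand side is then an $(\ell+1)$-tensor of rank at most $r+\dim E+2K'$. The difference between the two sides vanishes for all $v$ in a subspace of codimension $\gamma$, so it has rank at most $\gamma$. Hence $K\le r+\dim E+2K'+\gamma$.
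\end{proof}

\begin{cor}\label{cor:chain}
Let $f=(f_1,\dots,f_r)$ be polynomials on $(\CC^m)^k$, let $i\in[k]$, and let $\gamma\ge1$ be an integer. The set of points at which $D_1\cdots D_kf$ has rank at least $2^k(r+\gamma)$, but $D_if_1,\dots,D_if_r$ are linearly dependent, has codimension at least $\gamma$.
\end{cor}

\begin{proof}
By symmetry we may take $i=1$. Let $K_1=1$ and $K_{\ell+1}=2K_\ell+r+\gamma$, so that $K_k\le2^k(r+\gamma)$. At each point of our set there is some $\ell<k$ such that $D_1\cdots D_\ell f$ has rank less than $K_\ell$, while $D_1\cdots D_{\ell+1}f$ has rank at least $K_{\ell+1}$. Fix $\ell$, and fix all blocks except the $(\ell+1)$-th. By Lemma~\ref{lem:tangent} with $E=\{0\}$, these two conditions confine the remaining block to a set of codimension at least $\gamma$.
\end{proof}

We can now prove the inequality.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
We use induction on $k$, treating all $r$ at once. If $k=1$, then the gradients of $f_1,\dots,f_r$ are independent at every point of $Z$. So $\dim Z\le m-r$, and Lemma~\ref{lem:grid} gives the result.

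Now let $k\ge2$, and put $K=r(4j)^k$ and $K'=rj(4j)^{k-1}=K/4$. Write points as $(x,y)$, where $y$ is the last block. Let $Z_0$ be the set of points of $Z$ at which $D_kf_1,\dots,D_kf_r$ are independent. Since $K\ge2^k(r+rk)$, Corollary~\ref{cor:chain} and Lemma~\ref{lem:grid} give $\Pr(X\in Z\setminus Z_0)=O(N^{-rk})$. As $\alpha_k\le k$, it remains to deal with $Z_0$.

Let $s=\lceil N^{1/j}\rceil$. Divide each of the $m$ sets belonging to the last block into groups of between $s$ and $2s$ consecutive elements. This divides the range of $y$ into cells. For a cell $Q$, let $\rho(x,Q)$ be the proportion of $y\in Q$ with $(x,y)\in Z_0$. Choose $x$ uniformly at random, and independently choose $Q$ with probability proportional to its size. Then $\Pr(X\in Z_0)=\E\rho$.

For each fixed $x$, the set $\{y:(x,y)\in Z_0\}$ has dimension at most $m-r$. By Lemma~\ref{lem:grid} it meets $O((N/s)^{m-r})$ cells, and each cell is chosen with probability at most $(2s/N)^m$. Hence
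\begin{equation}\label{eq:tube}
\Pr(\rho>0)=O\big((s/N)^r\big)=O\big(N^{-r(1-1/j)}\big).
\end{equation}

For $a\le j$, say that $(y_1,\dots,y_a)$ is \emph{good} for $x$ if each $(x,y_i)$ lies in $Z_0$, and the tuple of all $ra$ tensors $D_1\cdots D_{k-1}f_b(x,y_i)$ has rank at least $K'$. The empty sequence is good. Suppose that $(y_1,\dots,y_{a-1})$ is good, and let $E$ be the span of its tensors. If $(x,y)\in Z_0$ but $(y_1,\dots,y_{a-1},y)$ is not good, then $y$ belongs to the set $Y$ of Lemma~\ref{lem:tangent}, with $\Phi(y)=D_1\cdots D_{k-1}f(x,y)$. This set has codimension at least
\[K-2K'-rj=K/2-rj\ge rjk.\]
By Lemma~\ref{lem:grid}, it contains only an $O(s^{-rjk})$-fraction of any cell. So we can choose $\rho_0>0$, with $\rho_0=O(N^{-rk})$, such that this fraction is always at most $\rho_0/2$.

Now choose $y_1,\dots,y_j$ independently and uniformly from $Q$. Given $x$ and $Q$ with $\rho\ge\rho_0$, we see by exposing the $y_i$ one at a time that the sequence is good with probability at least $(\rho/2)^j$.

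On the other hand, $(y_1,\dots,y_j)$ is independent of $x$. Fix any outcome of this sequence, and consider the $rj$ polynomials $x\mapsto f_b(x,y_i)$ on $(\CC^m)^{k-1}$. If the sequence is good for $x$, then all these polynomials vanish at $x$, and their mixed derivatives at $x$ have rank at least $rj(4j)^{k-1}$. By induction, this has probability $O(N^{-rj\alpha_{k-1}})$. Comparing the two estimates gives
\begin{equation}\label{eq:moment}
\E\big[\rho^j\mathbf 1_{\rho\ge\rho_0}\big]=O\big(N^{-rj\alpha_{k-1}}\big).
\end{equation}
Finally, by H\"older's inequality, \eqref{eq:tube} and \eqref{eq:moment},
\[\E\rho\le\rho_0+\Pr(\rho>0)^{1-1/j}\,\E\big[\rho^j\mathbf 1_{\rho\ge\rho_0}\big]^{1/j}
=O\big(N^{-rk}+N^{-r(1-1/j)^2-r\alpha_{k-1}}\big)=O(N^{-r\alpha_k}).\qedhere\]
\end{proof}

\section{Deducing the main theorems}\label{sec:deduce}

To apply Lemma~\ref{lem:key}, we must find disjoint blocks of variables on which the derivative of $f$ has high rank. We identify a $k$-tensor on $\CC^n$ with its array of entries $T(i_1,\dots,i_k)$. A \emph{block system} is a tuple $I=(I_1,\dots,I_k)$ of disjoint ordered $m$-element subsets of $[n]$, and $T_I$ denotes the corresponding $m\times\dots\times m$ subtensor. The next lemma is a variant of results of Karam~\cite{Kar22} and of Draisma and Karam~\cite{DK24}. We include a proof, whose second half follows the approach of \cite{DK24}.

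\begin{lem}\label{lem:blocks}
For any $k\ge2$ and $K_0\ge1$ there are integers $m$ and $K$, and a polynomial $P$ of degree $m$ in the entries of a $k$-tensor on $\CC^m$, with the following properties.
\begin{itemize}
\item[(a)] $P$ vanishes on every tensor of rank less than $K_0$.
\item[(b)] If $T$ is a $k$-tensor on $\CC^n$ with $P(T_I)=0$ for every block system $I$, then $T$ agrees with a tensor of rank at most $K$ at all tuples of distinct indices.
\end{itemize}
\end{lem}

\begin{proof}
Let $L=2^kK_0$, and choose $m$ with $m!>L^{km}$. Every tensor of rank less than $K_0$ can be written as $\sum_{u=1}^LU_uV_u$, where the division of the arguments between $U_u$ and $V_u$ is fixed in advance. For each tuple $\sigma=(\sigma_2,\dots,\sigma_k)$ of permutations of $[m]$, let
\[M_\sigma(T)=\prod_{b=1}^mT(b,\sigma_2(b),\dots,\sigma_k(b)).\]
Substitute $T=\sum_uU_uV_u$ and expand. Each resulting monomial in the entries of the $U_u$ and $V_u$ uses each of the $km$ indices exactly once. Such a monomial is specified by first assigning each index to some $u$, and then grouping the indices assigned to $u$ into entries of $U_u$ and $V_u$. If $u$ receives $m_u$ indices from each direction, there are $(m_u!)^{k-2}$ groupings. So at most $L^{km}(m!)^{k-2}<(m!)^{k-1}$ monomials can occur, and some nontrivial combination $P=\sum_\sigma c_\sigma M_\sigma$ satisfies (a). After permuting the indices in each direction, we may assume that $c_{\mathrm{id}}\ne0$.

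For $0\le a\le m$, let $P_a$ be the sum of $c_\sigma\prod_{b\le a}T(b,\sigma_2(b),\dots,\sigma_k(b))$ over those $\sigma$ whose permutations fix every $b>a$. This is a polynomial on $a\times\dots\times a$ tensors, with $P_0=c_{\mathrm{id}}$ and $P_m=P$. Given $T$ as in (b), take the least $a\ge1$ such that $P_a$ vanishes on all subtensors of $T$ with disjoint ordered index sets of size $a$. Fix disjoint ordered index sets of size $a-1$ on which $P_{a-1}$ takes a value $\pi_0\ne0$, and let $J$ be their union.

Appending any distinct indices $i_1,\dots,i_k\notin J$ to these sets, we obtain
\[0=\pi_0\,T(i_1,\dots,i_k)+R(i_1,\dots,i_k),\]
where $R$ collects the terms of $P_a$ in which some permutation moves $a$. In such a term, the factor containing $i_1$ does not contain all of $i_1,\dots,i_k$. So $R$ has rank at most $(m!)^{k-1}$. We can correct $-R/\pi_0$ on the tuples that meet $J$ by adding a tensor of rank at most $k|J|$. This proves (b) with $K=(m!)^{k-1}+k^2m$.
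\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:inverse}, \ref{thm:local} and \ref{thm:expand}]
For Theorem~\ref{thm:inverse}, put $k=d$. Let $j=\lceil2k/\eps\rceil$, so that $\alpha_k\ge k-\eps$. Take $m$, $K$ and $P$ from Lemma~\ref{lem:blocks}, with $K_0=(4j)^k$. For a block system $I$, let $P_I(x)=P(D^kf(x)_I)$, where $D^kf(x)$ is the full $k$-th derivative of $f$. This is a polynomial in $x$ of degree at most $md$.

Suppose that $P_I(x)=0$ for all $I$. Then $D^kf(x)$ agrees at distinct indices with a tensor $T'$ of rank at most $K$. The form $y\mapsto T'(y,\dots,y)/k!$ has Schmidt rank at most $K$, and it has the same squarefree degree-$k$ coefficients as $f(x+y)$. Thus
\begin{equation}\label{eq:some-I}
\rank_k(f,x)>K\quad\text{implies that}\quad P_I(x)\ne0\text{ for some }I.
\end{equation}

Next, we claim that for each $I$, each $z$ and each $p$-spread $X$,
\begin{equation}\label{eq:each-I}
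\Pr\big(f(X)=z\text{ and }P_I(X)\ne0\big)=O_{k,\eps,d}(p^{k-\eps}).
\end{equation}
Let $N=\lfloor1/p\rfloor\ge1/(2p)$. The law of each $X_i$ is a mixture of uniform distributions on $N$-element sets. Indeed, if $q$ is its quantile function and $u$ is uniform in $(0,1)$, then the values $q((u+a)/N)$, for $0\le a<N$, are almost surely distinct. So we may assume that each $X_i$ is uniform on $N$ points. After conditioning on the variables outside $I$, the bound \eqref{eq:each-I} follows from Lemma~\ref{lem:blocks}(a) and Lemma~\ref{lem:key}.

Theorem~\ref{thm:local} now follows from \eqref{eq:some-I} and \eqref{eq:each-I} by a union bound over $I$. In the setting of Theorem~\ref{thm:inverse}, each $P_I$ is constant. If the desired form $h$ does not exist, then one of these constants is nonzero, and \eqref{eq:each-I} contradicts the hypothesis when $C$ is large.

Finally, in the setting of Theorem~\ref{thm:expand}, some $P_I$ is a nonzero polynomial. We may assume that $N\ge2md$. By the Schwartz--Zippel lemma, $P_I$ is nonzero on at least half of $A_1\times\dots\times A_n$. By \eqref{eq:each-I} with $p=1/N$, the polynomial $f$ takes $\Omega(N^{k-\eps})$ values on these points.
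\end{proof}

\section{Counting integer points}\label{sec:integer}

In this section we prove Theorem~\ref{thm:birch}. Write $f=(f_1,\dots,f_r)$ and $F=(F_1,\dots,F_r)$. We will twice use the following observation. If a symmetric $\ell$-tensor $T$, with $\ell\ge2$, has rank at most $K$, then the singular locus of the form $T(h,\dots,h)$ has codimension at most $2K$. Indeed, this form is a sum of $K$ products of forms of positive degree, and its gradient vanishes wherever all the factors do.

\subsection{Large degree}

\begin{lem}\label{lem:large-degree}
Let $2\le\ell\le d$ and $j\ge2$, and let $f$ satisfy the hypothesis of Theorem~\ref{thm:birch} with $K=3r(4j)^\ell$. Then $f$ has $O(N^{n-r\alpha_\ell})$ integer zeros in $[-N,N]^n$, where $\alpha_\ell=1+(\ell-1)(1-1/j)^2$.
\end{lem}

\begin{proof}
Let $K_0=r(4j)^\ell$, and let $Y$ be the set of $x\in\CC^n$ at which $D^\ell f(x)$ has rank less than $K_0$. To bound $\dim Y$, consider
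\[V=\big\{([c],x,h)\in\mathbb P^{r-1}\times\CC^n\times\CC^n: c\cdot D^\ell f(x)[h,\dots,h,\,\cdot\,]=0\big\}.\]
For fixed $c$, the fibre of $V$ is defined by $n$ polynomials of degree at most $d-1$ in $(x,h)$. By considering its points at infinity, we see that its dimension is at most that of the cone defined by the degree-$(d-1)$ parts of these polynomials, namely
\[\{(x,h):c\cdot D^\ell F(x)[h,\dots,h,\,\cdot\,]=0\}.\]
By Euler's identity, and since $\ell\le d$, this cone meets the subspace $\{x=h\}$ in a copy of the singular locus of $c\cdot F$. The subspace has codimension $n$, so the cone has dimension at most $2n-K$. Hence $\dim V\le2n-K+r$.

By the observation above, the fibre of $V$ over each $x\in Y$ has dimension at least $n-2K_0$. So $\codim Y\ge K-2K_0-r\ge r\ell$. By Lemma~\ref{lem:grid}, $Y$ contains $O(N^{n-r\ell})$ integer points of $[-N,N]^n$.

To count the other zeros, apply Lemma~\ref{lem:key} to the polynomials $f(y_1+\dots+y_\ell)$, with $y_1,\dots,y_\ell$ independent and uniform in $\ZZ^n\cap[-\ell N,\ell N]^n$. Their mixed derivative is $D^\ell f(y_1+\dots+y_\ell)$. So the probability that $y_1+\dots+y_\ell$ is a zero of $f$ outside $Y$ is $O(N^{-r\alpha_\ell})$. This sum equals each integer point of $[-N,N]^n$ with probability $\Omega(N^{-n})$, and the lemma follows.
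\end{proof}

If $d>k$, we can take $\ell=k+1$ and $j=2k$. Then $\alpha_\ell\ge k$, which proves Theorem~\ref{thm:birch} in this case. Taking $j=2$ instead, we see that a nonsingular form in $n\ge3\cdot8^\ell$ variables, of degree at least $\ell$, has $O(N^{n-(\ell+3)/4})$ zeros. Together with the trivial bound $O(N^{n-1})$ for small $n$, this gives the estimate stated after Theorem~\ref{thm:birch}.

\subsection{The exact exponent}

For the finitely many degrees $2\le d\le k$, we need the bound $O(N^{n-rd})$.

Let $G$ be a finitely generated additive subgroup of $\CC^r$. The group $\Gh$ of homomorphisms $t\colon G\to\RR/\ZZ$ is a torus, and we write $\mu$ for its Haar probability measure. The integral $\int e(t(g))\,d\mu(t)$ equals $1$ if $g=0$, and equals $0$ otherwise. If $g_1,\dots,g_r\in G$ are linearly independent, then $(t(g_1),\dots,t(g_r))$ is uniform on $(\RR/\ZZ)^r$. Also, the map $t\mapsto qt$ preserves $\mu$ for every nonzero integer $q$.

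Given a positive integer $B$, let $\cB=\ZZ^n\cap[-B,B]^n$. For a multilinear map $\theta\colon(\ZZ^n)^d\to\RR/\ZZ$ and for $x=(x_2,\dots,x_d)$, write $\theta(\cdot,x)\in(\RR/\ZZ)^n$ for the vector of values obtained by putting the standard basis vectors in the first argument. Define
\[\pi(\theta,\delta)=\Pr_{x\in\cB^{d-1}}\big(\Vert\theta(\cdot,x)\Vert\le\delta\big).\]
When $d=1$, this is either $0$ or $1$. A multilinear map $T\colon(\ZZ^n)^d\to G$ can be viewed as an $r$-tuple of $d$-tensors, and we write $tT$ for its composition with $t\in\Gh$. The main estimate is the following.

\begin{lem}\label{lem:measure}
For any integers $d\ge2$ and $r,A\ge1$ there is $K=K(d,r,A)$ with the following property. Let $B$ be sufficiently large in terms of $d,r,A,n$, and let $T\colon(\ZZ^n)^d\to G\su\CC^r$ be a multilinear map of rank at least $K$. Then for every $\delta>0$,
\[\mu\{t:\pi(tT,\delta)\ge B^{-A}\}\le(B^{4d+1}\delta)^r.\]
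\end{lem}

The point is that the exponent of $B$ on the right does not depend on $A$. We postpone the proof to Section~\ref{sec:measure}.

We connect this lemma to exponential sums using Davenport's shrinking lemma~\cite[Lemma~12.6]{Dav05}. It states that for a real symmetric $n\times n$ matrix $M$, and for $N\ge2$, $0<\eta\le1/N$ and $0<z\le1$,
\begin{equation}\label{eq:shrink}
|\{x\in\ZZ^n:|x|<zN,\ \Vert Mx\Vert<z\eta\}|\ge c_nz^n\,|\{x\in\ZZ^n:|x|<N,\ \Vert Mx\Vert<\eta\}|,
\end{equation}
where $c_n>0$ depends only on $n$. The next lemma is the classical argument of \cite{Bir62}, with one extra use of the Cauchy--Schwarz inequality to avoid logarithms.

\begin{lem}\label{lem:weyl}
Let $\varphi\in\RR[x_1,\dots,x_n]$ have degree at most $d$, where $d\ge2$, and let $\theta$ be $D^d\varphi$ reduced modulo $1$. If $2\le B\le N$ and $|\E_{x\in[N]^n}e(\varphi(x))|\ge\lambda$, then
\[\pi(\theta,B^{d-1}N^{-d})=\Omega(\lambda^{2^d}).\]
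\end{lem}

\begin{proof}
Apply Weyl differencing $d-1$ times, sum the resulting linear phases, and then apply the Cauchy--Schwarz inequality once more. This gives
\[\lambda^{2^d}=O\Big(N^{-n(d-1)}\sum_{|x_2|,\dots,|x_d|<N}\ \prod_{i=1}^n\min\big(1,(N\Vert\theta(\cdot,x)_i\Vert)^{-2}\big)\Big).\]
Fix $x_3,\dots,x_d$, and divide $(\RR/\ZZ)^n$ into half-open cubes of side $1/N$. The number of $x_2$ with $\theta(\cdot,x)$ in a given cube is at most $2^n$ times the number with $\Vert\theta(\cdot,x)\Vert<1/N$, as we see by taking differences of such vectors $x_2$ within one orthant. Since $\sum_aa^{-2}$ converges, we can sum over the cubes. We conclude that $\Omega(\lambda^{2^d}N^{n(d-1)})$ of the tuples $x$ satisfy $\Vert\theta(\cdot,x)\Vert<1/N$.

Now apply \eqref{eq:shrink} with $z=B/N$ to each of $x_2,\dots,x_d$ in turn. The relevant matrices are symmetric because $D^d\varphi$ is. We obtain $\Omega(\lambda^{2^d}B^{n(d-1)})$ tuples with $|x_2|,\dots,|x_d|<B$ and $\Vert\theta(\cdot,x)\Vert<B^{d-1}N^{-d}$.
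\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:birch} for $d\le k$]
Translation does not change $F$, so it suffices to count zeros in $[N]^n$. Let $G\su\CC^r$ be generated by the coefficient vectors of $f$, and let $T=D^df$. By the observation at the start of this section, $T$ has rank at least $K/2$. We choose $K$ so that Lemma~\ref{lem:measure} applies with $A=10rd2^d$.

Let $\psi(t)=\E_{x\in[N]^n}e(t(f(x)))$, and note that $t(f(x))$ is the reduction modulo $1$ of a real polynomial of degree at most $d$. Given $0<\lambda\le1$, let $B=\lceil C\lambda^{-2^d/A}\rceil$, where $C$ is a large constant. If $B\le N$, then by Lemma~\ref{lem:weyl} every $t$ with $|\psi(t)|\ge\lambda$ satisfies $\pi(tT,B^{d-1}N^{-d})\ge B^{-A}$. So Lemma~\ref{lem:measure} gives
\[\mu\{t:|\psi(t)|\ge\lambda\}\le(B^{5d}N^{-d})^r=O(\lambda^{-1/2}N^{-rd}).\]
If $B>N$, the same bound is trivial. Hence the proportion of $x\in[N]^n$ with $f(x)=0$ is
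\[\int\psi\,d\mu\le\int_0^1\mu\{t:|\psi(t)|\ge\lambda\}\,d\lambda=O(N^{-rd}).\qedhere\]
\end{proof}

\section{Bounding the measure of the structured frequencies}\label{sec:measure}

In this section we prove Lemma~\ref{lem:measure}. We first treat the case where $\delta$ is at least a fixed negative power of $B$, and then reduce the general case to this one. Throughout, $B$ is sufficiently large in terms of $d,r,A,n$.

We begin with an approximate version of Lovett's positive correlation inequality for multilinear forms~\cite{Lov19}.

\begin{lem}\label{lem:correlation}
Let $\theta,\theta'\colon(\ZZ^n)^d\to\RR/\ZZ$ be multilinear. The proportion of $x\in\cB^{d-1}$ for which both $\Vert\theta(\cdot,x)\Vert$ and $\Vert\theta'(\cdot,x)\Vert$ are at most $2^{d-1}\delta$ is at least $4^{-nd}\pi(\theta,\delta)\pi(\theta',\delta)$.
\end{lem}

\begin{proof}
Consider sets $U,U'\su\cB$ with densities $\beta,\beta'$. Since $|\cB-\cB|\le2^n|\cB|$, some translate of $U'$ meets $U$ in at least $2^{-n}\beta\beta'|\cB|$ points. A $2^{-n}$-fraction of these points lie in one orthant, and their differences lie in $\cB$. So $(U-U)\cap(U'-U')\cap\cB$ has density at least $4^{-n}\beta\beta'$.

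Now start with independent tuples $x$ and $x'$, one for $\theta$ and one for $\theta'$, and identify $x_i$ with $x_i'$ for one index $i$ at a time. At each step, condition on all the other vectors and apply the previous paragraph to the two sets of vectors $x_i$ and $x_i'$ satisfying the current bounds. By linearity, the step doubles the bounds and loses a factor of at most $4^n$ in the probability.
\end{proof}

\subsection{The case where $\delta$ is not too small}

\begin{lem}\label{lem:coarse}
For any integers $d,r,A\ge1$ there is $K=K(d,r,A)$ with the following property. If $T\colon(\ZZ^n)^d\to G\su\CC^r$ is a multilinear map of rank at least $K$, and $\delta\ge B^{-A}$, then the set $S=\{t:\pi(tT,\delta)\ge B^{-A}\}$ satisfies $\mu(S)\le(B^{4d}\delta)^r$.
\end{lem}

The idea is to show that the slices of the maps $tT$, for $t\in S$, are essentially confined to a single group $W$ which does not depend on $t$. This is in the spirit of Flanders' theorem on linear spaces of low-rank matrices~\cite{Fla62}. We find $W$ by a greedy dissociativity argument, of the kind used in inverse Littlewood--Offord theory~\cite{TV09}. We then combine many slices into one system, and pay for the size of $W$ only once.

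\begin{proof}
We use induction on $d$, treating all $r$ and $A$ at once. If $d=1$, take $K=1$. Then $T$ sends some $r$ of the standard basis vectors to linearly independent elements of $G$, so $\mu(S)\le(2\delta)^r$.

Let $d\ge2$ and $\lambda=B^{-A}$. We may assume that $\mu(S)>\delta^r\ge\lambda^r$. For $h\in\ZZ^n$, let $T_h$ be the $(d-1)$-linear map obtained by putting $h$ in the last argument of $T$. For $t\in S$, the set
\[H_t=\{h\in\cB:\pi(tT_h,\delta)\ge\lambda/2\}\]
has density at least $\lambda/2$ in $\cB$. Call $h\in\cB$ \emph{popular} if $S_h=\{t\in S:h\in H_t\}$ has measure at least $\lambda\mu(S)/4$. By averaging, at least a $(\lambda/4)$-fraction of $\cB$ is popular.

For $a\ge1$, let $\mathcal L(a)$ be the set of $(d-1)$-linear maps $\theta$ to $\RR/\ZZ$ with $\pi(\theta,aB\delta)\ge B^{-a}$. These sets are symmetric and increase with $a$. By Lemma~\ref{lem:correlation},
\begin{equation}\label{eq:sum}
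\mathcal L(a)+\mathcal L(a)\su\mathcal L(2^da).
\end{equation}
Moreover,
\begin{equation}\label{eq:multiple}
qtT_h\in\mathcal L(A+2)\qquad\text{whenever }h\in H_t,\ q\in\ZZ\text{ and }|q|\le2B+1.
\end{equation}
Below, $a_1,\dots,a_4$ are integers depending only on $d$, $r$ and $A$. Let $a_1=4^d(A+2)$ and $J=4A+2$.

\begin{claim}\label{claim:W}
There are popular vectors $h_1,\dots,h_i$, with $0\le i<J$, such that the group
\[W=\{t_1T_{h_1}+\dots+t_iT_{h_i}:t_1,\dots,t_i\in\Gh\}\]
satisfies $\mu\{t\in\Gh:tT_h\in W+\mathcal L(a_1)\}\ge\mu(S)/(2B)$ for every popular $h$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:W}]
We choose $h_1,h_2,\dots$ greedily. Let $W_i$ be the group defined by the first $i$ vectors, with $W_0=\{0\}$. Say that $(t,h)$ is \emph{$i$-free} if there is no $q\in[B]$ with $qtT_h\in W_i+\mathcal L(a_1)$. If there is a popular $h$ such that $(t,h)$ is $i$-free for more than half of the $t\in S$, we take it as $h_{i+1}$. Otherwise we stop.

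Suppose that this process produces $J$ vectors. By averaging, there are $t\in S$ and a set $I\su[J]$ of size $2A+1$ such that $(t,h_i)$ is $(i-1)$-free for every $i\in I$. The set $H'=H_t+\{(2B+1)h:h\in H_t\}$ has exactly $|H_t|^2=\Omega(B^{2n-2A})$ elements. Consider its $B^{2A+1}$ translates by the vectors $\sum_{i\in I}q_ih_i$, with $q_i\in[B]$. They all lie in a box with $O(B^{2n})$ integer points, so two of them intersect. Hence
\[\sum_{i\in I}q_ih_i\in H'-H'\]
for some integers $q_i$, not all zero, with $|q_i|<B$. By \eqref{eq:multiple} and \eqref{eq:sum}, it follows that $\sum_{i\in I}q_itT_{h_i}\in\mathcal L(a_1)$. Let $i$ be the largest index with $q_i\ne0$. Then $|q_i|\,tT_{h_i}\in W_{i-1}+\mathcal L(a_1)$, a contradiction.

So the process stops with some $i<J$, and we let $W=W_i$. For each popular $h$, at least half of the $t\in S$ have some $q\in[B]$ with $(qt)T_h\in W+\mathcal L(a_1)$. A single $q$ works for a set of $t$ of measure at least $\mu(S)/(2B)$. The claim follows, since $t\mapsto qt$ preserves $\mu$.
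\end{proof}

Next we cover $W$. If $h$ is popular, then $\mu(S_h)\ge\lambda^{r+2}$. By taking a maximal family of disjoint translates of $S_h$, we see that $\Gh$ is covered by at most $\lambda^{-(r+2)}$ translates of $S_h-S_h$. Apply this to $h_1,\dots,h_i$, and let $j=A(r+2)J$. By \eqref{eq:multiple} and \eqref{eq:sum}, the group $W$ is covered by at most $B^j$ translates of $\mathcal L(a_2)$, for a suitable $a_2$.

Now let $h_1',\dots,h_j'$ be any popular vectors, and consider
\[T'=(T_{h_1'},\dots,T_{h_j'})\colon(\ZZ^n)^{d-1}\to G^j\su\CC^{rj}.\]
For $\mathbf t=(t_1,\dots,t_j)\in\Gh^j$ we have $\mathbf tT'=t_1T_{h_1'}+\dots+t_jT_{h_j'}$. By Claim~\ref{claim:W}, for a set of $\mathbf t$ of measure at least $(\mu(S)/(2B))^j$, each of these $j$ summands lies in $W+\mathcal L(a_1)$. Since $W$ is a group, \eqref{eq:sum} shows that all the resulting sums lie in a union of at most $B^j$ translates of $\mathcal L(a_3)$, for a suitable $a_3$. Keep those $\mathbf t$ belonging to the most frequent translate, and subtract one of them from the others. With $a_4=2^da_3$, which we may assume is at least $A$, we obtain
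\begin{equation}\label{eq:system}
\mu\{\mathbf t\in\Gh^j:\mathbf tT'\in\mathcal L(a_4)\}\ge\Big(\frac{\mu(S)}{2B^2}\Big)^j.
\end{equation}

Let $K'=K(d-1,rj,a_4)$, and take $K=2K'+rj+A+1$. We can choose $h_1',\dots,h_j'$ one at a time so that $T'$ has rank at least $K'$. Indeed, apply Lemma~\ref{lem:tangent} with $\Phi(h)=T_h$, and with $E$ spanned by the tensors already chosen. It shows that at each step the forbidden vectors lie in a set of codimension at least $A+1$. By Lemma~\ref{lem:grid} they form an $O(B^{-A-1})$-fraction of $\cB$, so some popular vector is allowed.

By the induction hypothesis, applied with $a_4B\delta$ in place of $\delta$, the left-hand side of \eqref{eq:system} is at most $(B^{4(d-1)}a_4B\delta)^{rj}$. Taking $j$-th roots gives
\[\mu(S)\le2B^2(a_4B^{4d-3}\delta)^r\le(B^{4d}\delta)^r.\qedhere\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:measure}}

When $\delta$ is very small, we will show that the relevant frequencies lie near well-separated rational points. We can then dilate them about these points, and apply Lemma~\ref{lem:coarse} with a larger $\delta$.

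Let $S=\{t:\pi(tT,\delta)\ge B^{-A}\}$, and put
\[\lambda=B^{-A},\qquad H=\lambda^{-7},\qquad Q=H^{r+1},\qquad\delta_1=2^d\delta.\]
Choose $K\ge2^d(r+3A)$ large enough that Lemma~\ref{lem:coarse} applies with $A'=35A(r+1)$ in place of $A$. Since $B^{-A'}=Q^{-5}$, that lemma covers the case $\delta\ge Q^{-5}$. So we assume that $\delta<Q^{-5}$. We may also assume that $\mu(S)>\delta^r$.

For $t\in S$, let $\mathcal X_t$ be the set of $x\in\cB^{d-1}$ such that $\Vert tT(\cdot,x)\Vert\le\delta_1$ and the entries of $T(\cdot,x)\in G^n$ span $\CC^r$. By Corollary~\ref{cor:chain} and Lemma~\ref{lem:grid}, the spanning condition fails for only an $O(\lambda^3)$-fraction of all $x$. So by Lemma~\ref{lem:correlation}, for all $t,t'\in S$ the set $\mathcal X_t\cap\mathcal X_{t'}$ has density at least $\lambda^3$.

\begin{claim}\label{claim:rational}
There are a basis $g_1,\dots,g_r\in G$ of $\CC^r$ and a set $\mathcal X\su\cB^{d-1}$ with the following properties. For every $t\in S$, the set $\mathcal X\cap\mathcal X_t$ has density at least $\lambda^3/2$. For every $x\in\mathcal X$, each entry $b$ of $T(\cdot,x)$ satisfies an integer relation
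\begin{equation}\label{eq:relation}
vb=l_1g_1+\dots+l_rg_r,\qquad1\le v\le H,\quad|l_1|,\dots,|l_r|\le H.
\end{equation}
\end{claim}

\begin{proof}
Say that $x$ and $x'$ are \emph{linked} if $\mu\{t\in S:x,x'\in\mathcal X_t\}\ge\lambda^6\mu(S)/2$. By averaging, there is $t_0\in S$ such that the unlinked pairs in $\mathcal X_{t_0}\times\mathcal X_{t_0}$ have density at most $\lambda^6/2$ among all pairs. Since $\mathcal X_{t_0}$ has density at least $\lambda^3$, there is $x_0\in\mathcal X_{t_0}$ such that the elements of $\mathcal X_{t_0}$ not linked to $x_0$ have density at most $\lambda^3/2$. Let $\mathcal X$ be the set of all $x$ linked to $x_0$. The first property then follows from the bound on $\mathcal X_t\cap\mathcal X_{t_0}$.

Choose the basis $g_1,\dots,g_r$ among the entries of $T(\cdot,x_0)$. For $b$ as in the statement, the set
\[\{t\in\Gh:\Vert t(b)\Vert,\Vert t(g_1)\Vert,\dots,\Vert t(g_r)\Vert\le\delta_1\}\]
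has measure at least $\lambda^6\delta^r/2$. Let $L=\lfloor1/(2\delta_1)\rfloor$. The function $|L^{-1}\sum_{l=1}^Le(lu)|^2$ is $\Omega(1)$ when $\Vert u\Vert\le\delta_1$. Its Fourier coefficients lie in $[0,1/L]$, and are supported on $(-L,L)$. Hence the measure of our set is $O(\delta^{r+1})$ times the number of integer relations among $b,g_1,\dots,g_r$ with all coefficients in $(-L,L)$.

As the $g_i$ are independent, the integer relations form a cyclic group, and every nonzero relation involves $b$. If \eqref{eq:relation} had no solution, the number of relations just counted would be at most $1+2L/H$. The measure would then be $O(\delta^r(\delta+1/H))=O(\lambda^7\delta^r)$, a contradiction.
\end{proof}

Choose a homomorphism $\phi\colon G\to\RR^r$ sending $g_1,\dots,g_r$ to the standard basis. For $\sigma\in\RR^r$, define $t_\sigma\in\Gh$ by $t_\sigma(g)=\sigma\cdot\phi(g)\bmod1$. Let $\kappa(t)=(t(g_1),\dots,t(g_r))$, and let $\mathcal R$ be the set of $t\in\Gh$ such that $\kappa(t)$ is rational with a common denominator at most $Q$.

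\begin{claim}\label{claim:dilate}
Every $t\in S$ can be written as $t=t^*+t_\sigma$, with $t^*\in\mathcal R$ and $|\sigma|\le Q\delta_1$, in such a way that $\pi((t^*+t_{\Lambda\sigma})T,\Lambda\delta_1)\ge\lambda^3/2$ for every $\Lambda>0$.
\end{claim}

\begin{proof}
Take any $x\in\mathcal X\cap\mathcal X_t$, and choose $r$ independent entries of $T(\cdot,x)$. The right-hand sides of their relations \eqref{eq:relation} form an invertible integer matrix $M$, with entries of size at most $H$, such that $\Vert M\kappa(t)\Vert\le H\delta_1$. By Cramer's rule, $\kappa(t)$ differs from a rational vector with common denominator $|\det M|\le r!H^r\le Q$ by a vector $\sigma$ with $|\sigma|\le r!H^r\delta_1\le Q\delta_1$. Then $t^*=t-t_\sigma$ lies in $\mathcal R$.

Now let $b$ be any entry of $T(\cdot,x')$, for any $x'\in\mathcal X\cap\mathcal X_t$. By \eqref{eq:relation}, the number $t^*(b)$ is rational with denominator at most $QH$, and $|\sigma\cdot\phi(b)|\le rHQ\delta_1<1/2$. Also,
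\[\Vert t^*(b)\Vert\le\delta_1+rHQ\delta_1<1/(QH),\]
so $t^*(b)=0$. Hence $|\sigma\cdot\phi(b)|=\Vert t(b)\Vert\le\delta_1$, and $\Vert(t^*+t_{\Lambda\sigma})(b)\Vert\le\Lambda\delta_1$. The claim follows, since $\mathcal X\cap\mathcal X_t$ has density at least $\lambda^3/2$.
\end{proof}

Distinct rational points of $(\RR/\ZZ)^r$ with denominators at most $Q$ are at least $Q^{-2}$ apart. So $(t^*,\sigma)\mapsto t^*+t_\sigma$ is injective on $\mathcal R\times\{|\sigma|<Q^{-2}/2\}$. The set $\mathcal R$ is a finite union of cosets of $\ker\kappa$. In the coordinates $(t^*,\sigma)$, the measure $\mu$ is the product of Haar measure on these cosets with Lebesgue measure in $\sigma$.

Let $\Lambda=Q^{-4}/\delta_1\ge1$, so that $|\Lambda\sigma|\le Q^{-3}$ for every $\sigma$ in Claim~\ref{claim:dilate}. The image of $S$ under $t^*+t_\sigma\mapsto t^*+t_{\Lambda\sigma}$ therefore has measure $\Lambda^r\mu(S)$. By Claim~\ref{claim:dilate}, this image is contained in $\{t:\pi(tT,Q^{-4})\ge B^{-A'}\}$. So Lemma~\ref{lem:coarse} gives
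\[\mu(S)\le\Lambda^{-r}(B^{4d}Q^{-4})^r=(B^{4d}\delta_1)^r\le(B^{4d+1}\delta)^r.\]
This proves Lemma~\ref{lem:measure}, and completes the proof of Theorem~\ref{thm:birch}.\qed

\section{Concluding remarks}\label{sec:concluding}

In Theorem~\ref{thm:inverse} the required rank grows as $\eps\to0$, just as in the quadratic theorems of \cite{KS20,JKSW}. Theorem~\ref{thm:birch} removes this loss for the uniform distribution on an interval. Its proof uses dilation by integers in an essential way, and we were not able to extend it to general distributions. We nevertheless expect the following.

\begin{conjecture}
For every $d\ge2$ there are constants $K$ and $C$, depending only on $d$, such that the conclusion of Theorem~\ref{thm:inverse} holds whenever $\sup_z\Pr(f(X)=z)\ge Cp^d$.
\end{conjecture}

Our results concern variables with small point probabilities, and they give no information when $p$ is a constant such as $1/2$. Also, although the coefficients may be complex, Lemma~\ref{lem:grid} uses the ordering of $\RR$. It would be interesting to prove Theorems~\ref{thm:inverse}--\ref{thm:expand} for complex-valued variables.

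Finally, we have not tried to optimise the rank requirements. Those in Lemmas~\ref{lem:key} and \ref{lem:large-degree} are exponential in the order of the derivative when $j$ is fixed, but those coming from Sections~\ref{sec:deduce} and \ref{sec:measure} are far larger. Does the uniform bound $O_{n,d}(N^{n-d})$ already hold for nonsingular forms in Birch's range $n>(d-1)2^d$? Can one obtain the exponent $n-k$, for all $d\ge k$, with a number of variables that is polynomial in $k$?

\end{document}
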